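\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\prob}{\mbox{\textsc{St-norm}}}
\newcommand{\Top}{\mathrm{Top}}

\begin{document}

\title{An approximation scheme for stochastic minimum-norm\\ load balancing on related machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jobs with independent random sizes must be assigned to $m$ machines of different speeds before the sizes are revealed. The goal is to minimize the expected value of a monotone symmetric norm of the load vector. For arbitrary norms and distributions on uniformly related machines, the best published approximation ratio is $O(\log m/\log\log m)$, due to Ibrahimpur and Swamy. We give a deterministic PTAS. It also covers unrelated machines of a fixed number of types, with arbitrary speeds within each type. Without looking at the norm, the scheme computes a polynomially long list of assignments, such that every assignment is matched within a factor of $1+\eps$, under all norms at once, by a member of the list. We build on the histogram guessing and the template-configuration program that Epstein and Levin used for scheduling on a stochastic number of machines.
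\end{abstract}

\noindent Keywords: Approximation schemes; Stochastic load balancing; Uniformly related machines; Symmetric norms.

\section{Introduction}
We study the assignment of jobs of uncertain sizes to machines of different speeds. The distribution of each size is known, but all jobs are assigned before any size is observed. The loads therefore form a random vector, and an assignment is judged by the expected value of a norm of this vector. For the maximum norm this is the problem of Kleinberg, Rabani and Tardos \cite{KRT}. Ibrahimpur and Swamy \cite{IS20} introduced the version with an arbitrary monotone symmetric norm.

Formally, there are $n$ jobs and $m$ machines. Machine $i$ has a type $\tau(i)\in\{1,\ldots,d\}$ and a rational speed $s_i>0$. For each type $\tau$, job $j$ has a non-negative random size $X_{j\tau}$, given as a finite list of rational values and probabilities. Sizes of different jobs are independent. An assignment $\sigma$ maps jobs to machines, and gives machine $i$ the load
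\[ L^\sigma_i=\sum_{j:\sigma(j)=i}X_{j\tau(i)}/s_i . \]
The number $d$ of types is a constant. The main case is $d=1$, that of {\em uniformly related machines}.

A norm $f$ on $\mathbb{R}^m$ is {\em monotone} if $0\le x\le y$ implies $f(x)\le f(y)$. It is {\em symmetric} if permuting the entries of a vector does not change its value. Examples are the $\ell_p$ norms, the norms $\Top_k$ (the sum of the $k$ largest absolute values), and maxima and positive combinations of these. Problem \prob\ asks for an assignment minimizing $\E f(L^\sigma)$, where $f$ is a monotone symmetric norm given by a value oracle.

We assume that $1/\eps$ is an integer larger than a suitable absolute constant. We let $\eta=\eps^{13}$, and let $\T$ be the set of integer powers of $1+\eta$. The notation $O(\cdot)$ hides absolute constants, $\log$ is binary, and $x^+=\max\{x,0\}$. It suffices to prove ratios of the form $1+O(\eps)$.

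\paragraph{An overview of our results.}
A polynomial time approximation scheme (PTAS) returns, for each fixed $\eps>0$ and in polynomial time, a solution whose cost is at most $1+\eps$ times the optimum. We give a deterministic PTAS for \prob. To our knowledge, not even a constant ratio has been published for related machines with general norms and distributions. The norm is consulted only in the last step, to choose from a list of candidates. Consequently, the scheme also handles any number of simultaneous norm constraints.

The problem is strongly NP-hard even for deterministic sizes, so it has no fully polynomial scheme unless P${}={}$NP. The exponent of our running time is $2^{\mathrm{poly}(d/\eps)}$. Thus the result is of theoretical interest, and we leave open whether the exponent can be made independent of $\eps$.

Our plan comes from Epstein and Levin \cite{EL}. They view the costs of the scenarios of an optimal solution as a monotone histogram and guess a coarse staircase above it. They then impose constraints only for the steps of the staircase, in an integer program that counts templates and configurations. We replace the scenarios by thresholds $t$, and use the histogram $t\mapsto\sum_i\E(L_i-t)^+$. Section~\ref{sec:hist} shows that, after a few machines are singled out, such histograms control all norms within a factor of $1+O(\eps)$.

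The quantity $\E(L_i-t)^+$ is the sum of two terms. One is linear in the job set and collects the excesses of single jobs over $t$. The other comes from several jobs adding up. In Section~\ref{sec:conf} we bound the second term at all thresholds from data at very few of them. For an additive error of $1/M$, this requires only $2^{\mathrm{poly}(\log\log M)}$ configurations.

The linear term is where the speeds matter. On identical machines its sum over all machines does not depend on the assignment. With speeds it does, and we get $\Theta(\log m)$ budget constraints. Configurations also have slots that must not be overfilled. Rounding is therefore a matching problem with many budgets, where a long alternating cycle may violate some budget whichever way it is rounded. In Section~\ref{sec:ptas} we avoid this by giving each machine a configuration at each of $O(\log^* n)$ levels of precision. At one level we schedule all but a few machines integrally and charge them to the budgets. The others pass, still fractional, to the next level, where fewer configurations, speeds and budgets matter. Only a constant number of machines reach the last level.

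\paragraph{Related work.}
For the expected makespan on identical machines, Kleinberg et al.\ \cite{KRT} gave a constant approximation. Goel and Indyk \cite{GI} gave a PTAS for exponential sizes, and De et al.\ \cite{DKLN} gave one for Poisson sizes. The first constant ratio for related machines is due to Gupta et al.\ \cite{GKNS}, and it holds for unrelated machines too. Molinaro \cite{Mol} extended it to $\ell_p$ norms. A recent variant, in which each job reserves several machines, is studied in \cite{AGIOS}.

The closest work is that of Ibrahimpur and Swamy. In \cite{IS20} they obtained the ratio $O(\log m/\log\log m)$ for general norms and distributions on unrelated machines. They obtained constant ratios for $\Top_k$ norms and for Bernoulli sizes, and expected a constant ratio to be achievable in general. They also showed that the expected number of loads above each threshold determines the objective up to a constant factor. Later they obtained the ratio $O(\log\log m)$ for identical machines \cite{IS22}. For Poisson sizes they obtained $2+\eps$ on unrelated machines and a PTAS on identical machines \cite{IS21}.

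For deterministic sizes, Hochbaum and Shmoys \cite{HS} gave a PTAS for the makespan on related machines. Jansen \cite{Jan} used a mixed integer program with few integer variables and a special treatment of slow machines, as we do. Kones and Levin \cite{KL} combined speeds with a fixed number of types. Short lists of solutions that are good for all norms are studied in \cite{GMS}. The problem solved in \cite{EL} was introduced by Buchem et al.\ \cite{BEKSW}. There the sizes are known and the number of machines is random.

Several of our tools are borrowed. We enumerate monotone sequences as in \cite{CS,IS20}. Poisson approximation \cite{LeCam} was applied to stochastic packing by Li and Yuan \cite{LY}, and effective sizes \cite{Hui} were applied to load balancing in \cite{KRT}. We also use Cram\'er's change of measure, an inequality in the style of Hoffmann-J{\o}rgensen \cite{HJ}, and the rounding method of Beck and Fiala \cite{BF}. Iterating on a shrinking fractional remainder goes back to Karmarkar and Karp \cite{KK}.

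\section{Reducing the objective to histograms}\label{sec:hist}
We scale $f$ so that $f(1,0,\ldots,0)=1$. Then $\max_i x_i\le f(x)\le\sum_i x_i$ for $x\ge0$. We apply $f$ to non-negative vectors of any length, by padding with zeros or by keeping the $m$ largest entries. The extension is still monotone, symmetric, convex and homogeneous. We use the majorization theorem: if $x,y\ge0$ and $\Top_k(x)\le\Top_k(y)$ for all $k$, then $f(x)\le f(y)$ (see \cite{MOA,IS22}). Let $C_x(t)$ be the number of entries of $x$ that exceed $t$.

\begin{lemma}\label{count}
For $x,y\ge0$ and $\alpha\ge1$, we have $f(x)\le\alpha f(y)+\int_0^\infty(C_x(t)-\alpha C_y(t))^+dt$.
\end{lemma}
\begin{proof}
Let $I$ be the integral. Since $\Top_k(x)=\int_0^\infty\min\{k,C_x(t)\}\,dt$, we have $\Top_k(x)\le\alpha\Top_k(y)+I$. The right side is the $\Top_k$ norm of the vector obtained from $\alpha y$ by adding $I$ to its largest entry. Apply majorization and the triangle inequality.
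\end{proof}

\paragraph{Heavy and light machines.}
Let $L^*$ be a vector of independent non-negative loads with $\E\max_iL^*_i\le1$, and let $\nu^*(t)=\E C_{L^*}(t)$. We have $\Pr[\max_iL_i^*>t]\ge1-e^{-\nu^*(t)}\ge\frac12\min\{1,\nu^*(t)\}$. Hence $\int_0^\infty\min\{1,\nu^*(t)\}\,dt\le2$, and Markov's inequality gives $\nu^*(2)\le1$. Let $\theta_0$ be the least $t\in\T$ with $t\ge\eps^5$ and $\nu^*(t)\le\eps^{-5}$. Then $\theta_0\le3$, and
\begin{equation}\label{tails}
\sum_i\E(L_i^*-2)^+\le2,\qquad \sum_i\E(L^*_i-\theta_0)^+\le2\eps^{-5}.
\end{equation}
Machine $i$ is {\em heavy} if $\Pr[L_i^*>\theta_0]>\eps^6$, and {\em light} otherwise. At most $\eps^{-11}$ machines are heavy. Each heavy machine forms a {\em group} on its own, and the light machines form one more group.

\begin{lemma}\label{compare}
Let $V$ be a vector of $m$ independent non-negative loads such that
\begin{enumerate}
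\item $\sum_{i\in g}\E(V_i-t)^+\le\sum_{i\in g}\E(L^*_i-t)^++\eps^{12}$ for every group $g$ and every $t\ge0$;
\item $\Pr[V_i>\theta_0]\le2\eps^6$ for every light machine $i$.
\end{enumerate}
Then $\E f(V)\le(1+O(\eps))\E f(L^*)+O(\eps)$.
\end{lemma}
\begin{proof}
Let $a=\eps^{-4}$ and $\alpha=\frac{1+\eps}{1-\eps}$. For $x\in\{V,L^*\}$, obtain $x'$ by appending $a$ entries equal to $\theta_0$. Obtain $x''$ from $x'$ by replacing the light entries with independent samples from the average of their distributions. We claim that each of $\E f(x')$ and $\E f(x'')$ is at most $\alpha$ times the other, plus $O(\eps)$.

Let $A'(t)$ and $A''(t)$ count the light entries above $t$ in $x'$ and $x''$. They are sums of independent indicators with the same mean $\nu(t)$. We couple the two vectors so that their other entries coincide.

Take a light entry $U$ of either vector, and let $p=\Pr[U>\theta_0]\le2\eps^6$. Let $\Pi_U$ be a Poisson process whose intensity is the law of $U$ restricted to $(\theta_0,\infty)$. It has exactly one point with probability $pe^{-p}\le p$, and we couple it with $U$ so that $U$ equals that point in this event. For $t\ge\theta_0$, the indicator of $U>t$ and the number of points above $t$ have the same mean. Their expected absolute difference is therefore at most $2(1-e^{-p})\Pr[U>t]$. The union of the processes has the same law for $x'$ and $x''$, so we may take it to be the same process. This gives $\E|A'(t)-A''(t)|\le8\eps^6\nu(t)$ for $t\ge\theta_0$. By \eqref{tails} and the first condition, the integral of this bound over $t\ge\theta_0$ is $O(\eps)$.

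For $t<\theta_0$, let $B'=(|A'-\nu|-\eps(\nu+a))^+$, and define $B''$ similarly. Then $(a+A')-\alpha(a+A'')\le B'+\alpha B''$, and symmetrically. We have $(|y|-c)^+\le y^4/c^3$ for $c>0$, and $\E(A'-\nu)^4\le3\nu^2+\nu\le3(\nu+a)^2$. Thus $\E B'\le3/(\eps^3a)=3\eps$, and the same holds for $B''$. The claim follows from Lemma~\ref{count}.

As a function of one entry $y$, the norm is convex, non-decreasing and $1$-Lipschitz. It is therefore a constant plus $\int(y-t)^+d\rho(t)$ for a measure $\rho$ of mass at most $1$. We replace the entries of $V''$ by those of $(L^*)''$ one at a time. By the first condition, all replacements in one group lower the expected norm by at most $\eps^{12}$. Hence $\E f(V'')\le\E f((L^*)'')+O(\eps)$.

It remains to remove the appended entries from $(L^*)'$. If $\theta_0\le2\eps^5$, their sum is at most $2\eps$. Otherwise we lower them to $\theta_1=\theta_0/(1+\eta)$, losing a factor of at most $1+\eta$. For $t<\theta_1$ we have $\nu^*(t)\ge a/\eps$. With $C=C_{L^*}(t)$, we get
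\[ \E\bigl(C+a-(1+2\eps)C\bigr)^+\le2\eps\,\E(\nu^*(t)/2-C)^+\le\eps, \]
using $(|y|-c)^+\le y^2/(4c)$ and $\mathrm{Var}\,C\le\nu^*(t)$. Lemma~\ref{count} and $f(V)\le f(V')$ complete the proof.
\end{proof}

\paragraph{Estimating the cost of an assignment.}
The next lemma lets us choose among candidate assignments deterministically.

\begin{lemma}\label{eval}
For a given $\sigma$ and a fixed $\eps$, the value $\E f(L^\sigma)$ can be computed within a factor of $1\pm O(\eps)$ in polynomial time.
\end{lemma}
\begin{proof}
We first justify truncation. Let the entries of $x$ be sums of disjoint sets of independent non-negative variables $X_j$, and let $T\ge\E\max_ix_i/\eps$. Let $\hat x$ result from replacing each $X_j$ by $\min\{X_j,T\}$, and put $\Sigma=\sum_j\E(X_j-T)^+$. Then
\[ (1-2\eps)(\E f(\hat x)+\Sigma)\le\E f(x)\le\E f(\hat x)+\Sigma . \]
The upper bound is the triangle inequality. For the lower bound, some $X_j$ exceeds $T$ with probability at most $\eps$, so $\sum_j\Pr[X_j>T]\le2\eps$. If $j$ is the first such index, then $f(x)\ge X_j\ge f(\hat x)+(X_j-T)-f(\hat x^{-j})$, where $\hat x^{-j}$ omits $X_j$. If there is none, then $x=\hat x$. Taking expectations and using independence proves the bound.

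Let $B_0$ be the total expected load, so that $B_0/n\le\E f(L^\sigma)\le B_0$. Truncate the processing times at $B_0/\eps$, and round them down to multiples of $\eps B_0/n^2$. The laws of the loads, and their expected maximum $B$, can now be computed exactly. If $B=0$ we are done. Otherwise truncate the loads themselves at $B/\eps$, and round them down to powers of $1+\eps$.

Let $A(t)$ count the entries in $(t,\eps^2B]$, and let $\nu(t)=\E A(t)$. Replace the entries that are at most $\eps^2B$ by a fixed vector with $\lfloor\nu(t)\rfloor$ entries above $t$, for every $t$. Since $\E(|A-\nu|-\eps\nu)^+\le1/(4\eps)$, Lemma~\ref{count} bounds the error by a factor of $1\pm O(\eps)$ and an additive term of $O(\eps B)$. The entries above $\eps^2B$ take only $O(\eps^{-2})$ values. We compute the law of their multiset by dynamic programming over the machines, and query $f$ once for each multiset.
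\end{proof}

\section{Configurations for one machine}\label{sec:conf}
In this section we fix a type and a speed, and write $X_j$ for the processing time of job $j$. We assume that $X_j$ takes values in $\T\cup\{0\}$. We fix an integer $\Lambda\ge\eta^{-3}$ and let
\[ M=2^{2^\Lambda},\quad \xi=\Lambda^{-1},\quad\gamma=\Lambda^{-3},\quad u=\Lambda^{-8},\quad u'=\Lambda^{-27},\quad D=\Lambda^6,\quad N=\Lambda^{22}. \]
Since $\eps$ is small, $\Lambda$ exceeds every absolute constant below, and $M$ exceeds every power of $\Lambda$ below. We also fix $\mu,\theta\in\T$ with $1/M\le\mu\le2$ and $2\eta\le\theta\le4$. The number $\mu$ is the intended mean load, and $\theta$ will be used to certify that a machine is light.

For a job set $S$, let $L_S=\sum_{j\in S}X_j$ and $R_S(t)=\E(L_S-t)^+$. Let $a_j(t)=\E(X_j-t)^+$. Let $\ell_j(t)=a_j(t)$ if $t\ge\eta\mu$, and $\ell_j(t)=0$ otherwise. Their sums over $S$ are $a_S(t)$ and $\ell_S(t)$.

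For a threshold $t\in\T$, which we usually omit from the notation, let $Y_j=\min\{X_j/t,1\}$ and $W_S=\sum_{j\in S}Y_j$. Separating the case that some $X_j$ reaches $t$ gives
\begin{equation}\label{split}
R_S(t)=a_S(t)+t\,\E(W_S-1)^+,\qquad R_S((1+\eta)t)\le a_S(t)+t\,\E(W_S-1-\eta)^+ .
\end{equation}
It also shows that the events $W_S>x$ and $L_S>xt$ coincide for $x<1$. Moreover, for $x,y\ge0$,
\begin{equation}\label{hj}
\E(W_S-x-y-1)^+\le\Pr[W_S>x]\cdot\E(W_S-y)^+ .
\end{equation}
Indeed, stop the summation when it first exceeds $x$. The partial sum is then at most $x+1$, and, given the stopping index, the remainder is stochastically dominated by $W_S$.

\paragraph{The data of a job at a threshold.}
Let $\V=\T\cap(u,1]$, so $|\V|\le\Lambda$. For $v\in\V$, let $q_j(v)=\Pr[Y_j=v]$. When $\Pr[Y_j\le u]>0$, let $G_j$ have the law of $Y_j$ conditioned on $Y_j\le u$. Its {\em effective size} is $\beta_j(\omega)=\frac1\omega\ln\E e^{\omega G_j}\in[0,u]$. We use it for $\omega$ in the set $\Omega$ of numbers $\xi^2(1+\xi^2)^i$, $i\ge0$, up to the first one that is at least $4\Lambda\ln M$. Thus $|\Omega|=O(\Lambda^3)$. We compute rational numbers $\hat\beta_j(\omega)\in[\beta_j(\omega),\beta_j(\omega)+u/n]$.

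\paragraph{Templates and configurations.}
A {\em configuration} $c$ has the following data.
\begin{enumerate}
\item At most $2\Lambda$ {\em anchors} from $\T\cap[\eta\mu,M^2]$, including the least point of this set. Each anchor $\bar t$ has a power of two $A(\bar t)\in[\bar tM^{-4},4]$. The {\em checkpoints} are $\theta$ and the points of $\T$ in the intervals $[\bar t,\Lambda^{29}\bar t]$. There are at most $\Lambda^2$ checkpoints.
\item For each checkpoint and each $v\in\V$, a power of two $\zeta_v\in[M^{-5},\Lambda^{-13}]$ called the {\em cap}, and an integer $b_v\in[0,2N]$. For each checkpoint and each $\omega\in\Omega$, a number $b_\omega\in\{0,u,2u,\ldots,2\Lambda,\infty\}$.
\item A multiset of at most $\Lambda^{26}$ templates, called {\em slots}, and an integer $b_0\in[0,N]$. The rounded means of the slots and the number $b_0\mu/N$ must add up to at most $(1+\eta/2)\mu$.
\end{enumerate}
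Here the {\em template} of job $j$ records $\E X_j$, rounded up to a multiple of $u'\mu$. For each checkpoint and each $v\in\T\cap(u',1]$, it also records $\max\{\Pr[Y_j\ge v],M^{-5}\}$, rounded up to a power of $1+\gamma$. We denote this last number by $p(v)$, and it is non-increasing in $v$.

A configuration consists of $O(\Lambda^{29})$ numbers, each with $2^{O(\Lambda)}$ possible values. Hence there are at most $2^{\Lambda^{31}}$ configurations.

A job is {\em admissible} if $a_j(\bar t)\le A(\bar t)$ for all anchors. It is {\em small} if, in addition, $\E X_j\le\mu/N$ and $q_j(v)\le\zeta_v$ for all checkpoints and all $v\in\V$. In that case $\Pr[Y_j>u]\le\Lambda^{-12}$. The small jobs form the {\em small cell}. For each template among the slots, the admissible non-small jobs with this template form a {\em big cell}, whose {\em capacity} is the number of such slots. All other jobs form the {\em forbidden cell}.

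The configuration has the following {\em weights}, which vanish outside the small cell, each with a {\em bound}:
\[
\begin{array}{c|cccc}
\text{weight of job } j & N\E X_j/\mu & a_j(\bar t)/A(\bar t) & q_j(v)/\zeta_v & \hat\beta_j(\omega)/(2u)\\ \hline
\text{bound} & b_0 & 1 & b_v & b_\omega/(2u)
\end{array}
\]
Weights with an infinite bound are omitted. There are at most $D$ weights, and they take values in $[0,1]$. For a vector $y\ge0$ indexed by jobs, a job set $Q$ and a weight $w$, write $y(Q)=\sum_{j\in Q}y_j$ and $w(y)=\sum_jw(j)y_j$. We say that $y$ {\em fits $c$ with slack $\Delta$} if
\begin{itemize}
\item $y$ vanishes on the forbidden cell;
\item $y(Q)$ is at most the capacity of $Q$ for every big cell $Q$;
\item $w(y)$ is at most the bound of $w$ plus $\Delta$ for every weight $w$.
\end{itemize}
We identify a job set with its indicator vector.

\paragraph{The estimates of a configuration.}
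For a checkpoint $t$, let $Z_t$ be the sum of the following independent variables.
\begin{itemize}
\item For each slot, a variable $\hat Y$ with values in $\{u'\}\cup(\T\cap(u',1])$, and with $\Pr[\hat Y\ge v]=p(v)$ for $v\in\T\cap(u',1]$.
\item For each $v\in\V$, a Poisson number of {\em items} of value $v$, with mean $\lambda_v=(1+\gamma)(b_v+3D)\zeta_v$.
\item A variable $\Gamma$. It is obtained by rounding up, to a multiple of $\xi$, a possibly infinite variable that exceeds $x$ with probability $H(x)=\min\{1,\min_{\omega\in\Omega}e^{-\omega(x-b_\omega-\xi)}\}$.
\end{itemize}
Let $p_c=\Pr[Z_\theta>1/(1+\eta)]$. For $t\in\T$, define
\[
e_c(t)=\begin{cases}
(1+\eta)\mu & \text{if } t<\eta\mu,\\[2pt]
\frac{t}{1-\eta}\int_{1+\eta}^{\Lambda}\Pr[Z_t>x]\,dx & \text{if $t$ is a checkpoint},\\[2pt]
\frac{4}{\eta t}\bigl(\Lambda^{27}A(\bar t)+e_c(\bar t)\bigr)^2 & \text{otherwise, where $\bar t$ is the last anchor below $t$}.
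\end{cases}
\]
The integral and $p_c$ are rounded up to rationals, with error at most $M^{-4}$. The summands of $Z_t$ have only $2^{\mathrm{poly}(\Lambda)}$ joint outcomes with $Z_t\le\Lambda$, so this takes time polynomial in $M$.

\begin{lemma}\label{sound}
If $y$ fits $c$ with slack $3D$, then $\sum_jy_j\E X_j\le(1+\eta)\mu$. If a job set $S$ fits $c$ with slack $3D$, then $\Pr[L_S>\theta/(1+\eta)]\le p_c$, and $R_S((1+\eta)t)\le\ell_S(t)+e_c(t)$ for every $t\in\T$.
\end{lemma}
\begin{proof}
The first claim follows from the condition on the rounded means and from $3D/N\le\eta/2$. It also settles the thresholds $t<\eta\mu$.

Let $t$ be a checkpoint. We show that $Z_t$ stochastically dominates $W_S$. A big job is dominated by the variable $\hat Y$ of its slot. For a small job, $Y_j$ is dominated by the sum of $G_j$ and an independent copy of $Y_j\mathbf 1[Y_j>u]$. The latter is dominated by the largest item when, for each $v$, we draw a Poisson number of items of value $v$ with mean $(1+\gamma)q_j(v)$. This holds because $1-e^{-(1+\gamma)p}\ge p$ for $0\le p\le\Lambda^{-12}$. These means add up to at most $\lambda_v$. Finally, $\sum_j\beta_j(\omega)\le b_\omega+6Du\le b_\omega+\xi$ over the small jobs. By Markov's inequality for $e^{\omega\sum G_j}$, the sum of their variables $G_j$ is dominated by $\Gamma$.

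This proves the claim on $p_c$. Since $\E W_S\le2/\eta$, inequality \eqref{hj} with $x=2/\eta^2$ and $y=1+\eta$ gives $\E(W_S-\Lambda)^+\le\eta\,\E(W_S-1-\eta)^+$. Therefore $t\,\E(W_S-1-\eta)^+\le e_c(t)$, and we apply \eqref{split}.

In the remaining case $t>\Lambda^{29}\bar t$. Inequality \eqref{hj} with $x=y=\eta/2$ and Markov's inequality give
\[ t\,\E(W_S-1-\eta)^+\le\frac4{\eta t}R_S(\eta t/4)^2\le\frac4{\eta t}R_S((1+\eta)\bar t)^2 . \]
Also $a_S(\bar t)\le(\Lambda^{26}+1+3D)A(\bar t)\le\Lambda^{27}A(\bar t)$. The anchor is a checkpoint, so $R_S((1+\eta)\bar t)\le\Lambda^{27}A(\bar t)+e_c(\bar t)$. Again we apply \eqref{split}.
\end{proof}

\paragraph{The configuration of a given job set.}
Let $S$ satisfy $\mu/(1+\eta)<\E L_S\le\mu$. We define a configuration $c(S)$ whose estimates are nearly tight for $S$.

Let $\phi(t)=R_S(t)/t+M^{-4}$. After an anchor $\bar t$, the next anchor is the first $t\in\T\cap(\bar t,M^2]$ with $\phi(t)<\phi(\bar t)^2/\Lambda$, if there is one. The ratio $\phi/\Lambda$ is at most $1/2$ at the first anchor, drops below its square at each later anchor, and is never below $M^{-5}$. So there are at most $\Lambda+4$ anchors. Let $A(\bar t)$ be $\max\{a_S(\bar t),\bar tM^{-4}\}$, rounded up to a power of two. All jobs of $S$ are admissible.

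For a checkpoint and $v\in\V$, let $\zeta_v$ be the least power of two $\zeta\ge M^{-5}$ with $\sum_{j\in S}\min\{q_j(v),\zeta\}\le2N\zeta$. Call $v$ {\em rare} if $\zeta_v<2M^{-5}$. Otherwise $\zeta_v/2$ fails the test, and hence
\begin{equation}\label{diffuse}
\sum_{j\in S}\min\{q_j(v),\zeta_v\}>N\zeta_v .
\end{equation}
The left side is at most $\E W_S/u\le\Lambda^9$, so $\zeta_v\le\Lambda^{-13}$ in both cases. At most $2N$ jobs of $S$ exceed a given cap, and at most $N$ have a mean above $\mu/N$. Thus $S$ has at most $\Lambda^{26}$ non-small jobs, and their templates are the slots.

Finally, $b_0$, $b_v$ and $b_\omega$ are the least permitted values for which $S$ fits with slack $0$. Rounding adds at most $(\Lambda^{26}u'+1/N)\mu\le\eta\mu/2$ to the mean, so $c(S)$ is a configuration. The set $S$ fills every big cell to its capacity.

Write $U\preceq U'$ if, for an absolute constant $C$,
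\[ \Pr[U>x]\le(1+C\xi)\Pr[U'>x-C\xi]+CM^{-4}\qquad\text{for all }x\le\Lambda . \]
This relation can be chained a constant number of times. It is preserved when an independent non-negative variable is added to both sides.

\begin{lemma}\label{dom}
At every checkpoint $t$ of $c(S)$, we have $Z_t\preceq W_S$.
\end{lemma}
\begin{proof}
We transform $Z_t$ in four steps.

{\em Replacing $\Gamma$.} Let $G$ be the sum of independent variables $G_j$ over the small jobs of $S$. Then $\E G\le2\E W_S\le\Lambda$. Let $\psi(\omega)=\ln\E e^{\omega G}$ and $\beta(\omega)=\psi(\omega)/\omega$. By convexity, $\beta$ is non-decreasing and $\beta\le\psi'$. If $\omega\in\Omega$ and $\beta(\omega)\le\Lambda$, then $b_\omega\le\beta(\omega)+2u\le\beta(\omega)+\xi$. We show that, for $x\le\Lambda$,
\[ H(x+3\xi)\le(1-\xi)^{-2}\Pr[G>x-2\xi]+M^{-4}, \]
which implies $\Gamma\preceq G$.

If $\E G\ge x-\xi$, then $\mathrm{Var}\,G\le u\Lambda$ and Chebyshev's inequality give $\Pr[G>x-2\xi]\ge1-\xi$. If $\psi'(\omega)\le x-\xi$ for the largest $\omega\in\Omega$, then $b_\omega\le x$ and $H(x+3\xi)\le e^{-\omega\xi}\le M^{-4}$.

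Otherwise $\psi'(\omega^*)=x-\xi$ for some $\omega^*\in(0,\max\Omega)$. Change the measure by the density $e^{\omega^*G-\psi(\omega^*)}$. The summands remain independent, and $G$ has mean $x-\xi$ and variance at most $u\Lambda$. So it lies in $(x-2\xi,x)$ with probability at least $1-\xi$. In the original measure this gives
\[ \Pr[G>x-2\xi]\ge(1-\xi)e^{-\omega^*y},\qquad\text{where } y=x-\beta(\omega^*)\in[0,\Lambda]. \]
If $\omega^*\le\xi^2$, this is at least $(1-\xi)^2$. If not, take $\omega\in\Omega$ with $\omega\le\omega^*\le(1+\xi^2)\omega$. Then $H(x+3\xi)\le e^{-\omega(y+\xi)}\le e^{-\omega^*y}$, as required.

{\em Removing unlikely values.} Delete all items of rare values. In the slot of each big job $j\in S$, replace $\hat Y$ by $0$ when it equals $u'$, or equals a value $v$ with $\Pr[Y_j\ge v]<M^{-5}$. Except with probability $M^{-4}$, the sum drops by at most $\Lambda^{26}u'=\xi$. The new variable of the slot exceeds any $x\ge0$ with probability at most $(1+\gamma)\Pr[Y_j>x]$.

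{\em Thinning.} Delete every slot variable, every $G_j$ and every item independently with probability $3\gamma$. Given the values of all these terms, Markov's inequality shows that more than a $\xi^2$ fraction of their sum is deleted with probability at most $3\xi$. So the sum before thinning is $\preceq$ the sum after it. For $j\in S$, let $U_j$ be what remains of its slot variable or of $G_j$.

{\em Sending the items to jobs.} For a non-rare value $v$, let
\[ \rho_j(v)=q_j(v)\mathbf 1[j\text{ is small}]+\gamma\min\{q_j(v),\zeta_v\}\le2\zeta_v . \]
By \eqref{diffuse} and the minimality of $b_v$, the sum of these numbers over $S$ is at least $(b_v-1+\gamma N)\zeta_v$. It is thus at least $(b_v+3D)\zeta_v$, and it is also at least $\gamma N\zeta_v$. Send each remaining item of value $v$ independently to a job $j\in S$, chosen with probability proportional to $\rho_j(v)$. Every job is chosen with probability at most $2\Lambda^{-19}$. Let $Y'_j$ be the maximum of $U_j$ and the items sent to $j$. These variables are independent, by Poisson splitting.

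The expected number of items of value $v$ sent to $j$ is at most $(1-3\gamma)(1+\gamma)\rho_j(v)\le\rho_j(v)/(1+\gamma)$. This is at most $\gamma q_j(v)$ for a big job, and at most $q_j(v)$ for a small job. For a big job and $x\ge0$, we get
\[ \Pr[Y_j'>x]\le\bigl((1-3\gamma)(1+\gamma)+\gamma\bigr)\Pr[Y_j>x]\le\Pr[Y_j>x]. \]
For a small job, $1-3\gamma\le\Pr[Y_j\le u]$ implies $\Pr[U_j>x]\le\Pr[x<Y_j\le u]$. The items add at most $\Pr[Y_j>\max\{x,u\}]$. Thus $W_S$ stochastically dominates $\sum_jY_j'$.

Now condition on the $U_j$ and on the numbers of items, and suppose that their total value exceeds $x\le\Lambda$. If $\sum_jU_j>x$, then $\sum_jY_j'>x$. Otherwise $\sum_jU_j\le\Lambda$, and we can fix at most $2\Lambda^9$ items that bring this sum above $x$. Two of them go to the same job with probability at most $4\xi$. The expected total of $U_j$ over the jobs that receive them is at most $4\Lambda^{-9}$, so this total exceeds $\xi$ with probability at most $\xi$. Hence $\sum_jY'_j>x-\xi$ with probability at least $1-5\xi$. The thinned sum is therefore $\preceq W_S$.
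\end{proof}

\begin{lemma}\label{complete}
For $c=c(S)$ we have $p_c\le(1+\eta)\Pr[L_S>\theta/(1+\eta)^2]+1/M$. For every $t\in\T$ we have $\ell_S(t)+e_c(t)\le(1+4\eta)R_S(t)+1/M$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{dom}. If $t<\eta\mu$, then $R_S(t)\ge(1-2\eta)\mu$, which suffices. If $t$ is a checkpoint, Lemma~\ref{dom} gives
\[ e_c(t)\le(1+2\eta)\,t\,\E(W_S-1)^++\Lambda^2tM^{-4}, \]
and we use \eqref{split} and $t\le\Lambda^{29}M^2$. This bound also shows that $\Lambda^{27}A(\bar t)+e_c(\bar t)\le\Lambda^{28}\bar t\phi(\bar t)$ for every anchor.

Any other threshold satisfies $t>\Lambda^{29}\bar t$ for the last anchor $\bar t$ below it. If $t\le M^2$, then $\phi(\bar t)^2\le\Lambda\phi(t)$ by the choice of anchors. Thus
\[ e_c(t)\le\frac{4\Lambda^{56}\bar t^{\,2}\phi(\bar t)^2}{\eta t}\le\frac{4t\phi(t)}{\eta\Lambda}\le\eta R_S(t)+\frac1M . \]
If $t>M^2$, then $\bar t\phi(\bar t)\le3$ gives $e_c(t)\le1/M$. In both cases we add $\ell_S(t)\le R_S(t)$.
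\end{proof}

\paragraph{Rounding within configurations.}
The next lemma allows machines of different types, speeds and values of $\mu$, with a common $\Lambda$.

\begin{lemma}\label{round}
Suppose that each machine $i$ has a configuration and a vector $y^i$ that fits it with slack $1$, and that $\sum_iy^i_j=1$ for every job under consideration. In polynomial time we can assign each such job $j$ to a machine with $y^i_j>0$, so that the job set of every machine fits its configuration with slack $3D$.
\end{lemma}
\begin{proof}
Consider the variables in $[0,1]$ on the support of $y$. Impose the job equations, the capacities of the big cells, and equations that keep the value of each weight on each machine. Repeatedly take a vertex and fix its integral variables. Then {\em release} every machine with at most $2D$ fractional variables in its small cell, by dropping its weight equations. After its release, each weight of a machine grows by at most $2D$.

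Suppose that a vertex has $F>0$ fractional variables, and that no further machine can be released. A job equation or a tight capacity that contains a fractional variable contains at least two. An unreleased machine has more than twice as many fractional variables in its small cell as it has weights. Each variable belongs to one job and to one cell of one machine. Hence at most $F$ tight constraints involve the fractional variables. Equality requires all these variables to lie in tight big cells. In that case, restricted to these variables, the job equations and the capacities have the same sum. So the rank is below $F$, a contradiction.
\end{proof}

\section{A PTAS for related machines}\label{sec:ptas}
Fix an assignment $\sigma^*$, called the {\em target}. The algorithm enumerates a polynomial number of guesses about it, and outputs one assignment for each guess whose program is feasible. We analyze the correct guess.

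\subsection{Preprocessing and guessing}

\paragraph{Guessing the scale.}
We keep only the $n$ fastest machines of each type. Moving the job sets of the target to them does not increase any norm, so we assume $m\le dn$. We rescale the sizes and speeds of each type so that its fastest machine has speed $1$.

If every job has size zero on some type, the problem is trivial. Otherwise the expected makespan of the target lies between $\max_j\min_\tau\E X_{j\tau}>0$ and $\sum_j\max_\tau\E X_{j\tau}/\min_is_i$. We guess it within a factor of $2$, and scale the sizes so that it lies in $(1/2,1]$. The cost of the target is then above $1/2$ for every normalized $f$, so additive errors of $O(\eps)$ are acceptable.

\paragraph{Levels of precision.}
Let $\Lambda_*=d\eta^{-3}$ and $\Lambda_1=\max\{\Lambda_*,\lceil\log\log(n+1)\rceil+2\}$. As long as $\Lambda_k>\Lambda_*$, let $\Lambda_{k+1}=\max\{\Lambda_*,\lceil40\log\Lambda_k\rceil\}$. This strictly decreasing sequence ends at $\Lambda_K=\Lambda_*$. Put
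\[ M_k=2^{2^{\Lambda_k}},\qquad\kappa_k=2^{\Lambda_k^{33}} . \]
For fixed $\eps$ and $d$, the numbers $M_1$ and $\kappa_1$ are polynomial in $n$, and $\kappa_K$ is a constant. We will use
\begin{equation}\label{params}
m\le\sqrt{M_1},\qquad M_{k+1}\ge\kappa_k^{10},\qquad\sum_kM_k^{-1/2}\le\eta,\qquad\sum_k3/\kappa_k\le\eta .
\end{equation}

\paragraph{Rounding sizes and speeds.}
We round positive sizes down to $\T$ and speeds up to $\T$. Undoing this increases every load by a factor of at most $(1+\eta)^2$.

To {\em set aside} a job for type $\tau$ means to put it on a fastest machine of that type and to exclude it from the loads that we analyze. By the triangle inequality, this costs at most $\E X_{j\tau}$. We set aside each job that has $\E X_{j\tau}\le1/M_1$ for some $\tau$, at a total cost of at most $n/M_1\le\eta$.

From now on, $L^*$ denotes the load vector of the target on the remaining rounded jobs. No load has increased, so $\E\max_iL_i^*\le1$.

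\paragraph{Guessing the histograms.}
We guess $\theta_0$ and the heavy machines of $L^*$, as defined in Section~\ref{sec:hist}, and let $\theta=(1+\eta)^2\theta_0$. Let $t_{\min}$ be the largest point of $\T$ that is at most $\eta/m$. The {\em heights} are the points $h\in\T\cap[\eta,2m]$. For each group $g$ and height $h$, we guess the least $t_{g,h}\in\T$ such that
\[ t_{g,h}\ge t_{\min}\qquad\text{and}\qquad\sum_{i\in g}\E(L_i^*-t_{g,h})^+\le h . \]
These pairs are the corners of a staircase above the histogram of the group.

\paragraph{Guessing the significant jobs.}
A {\em label} consists of a group, a type, a speed $s$, and a number $\mu\in\T$ with $\mu\le2$. It is {\em alive at level $k$} if $s\mu\ge1/M_k$. It is then alive at all earlier levels, and its {\em depth} is the last level at which it is alive. At most $2^{3\Lambda_k}$ labels are alive at level $k$.

A non-empty machine of the target gets the label in which $\mu$ is its mean load rounded up to $\T$. This label is alive at level $1$, since every remaining job has expected size above $1/M_1$. The functions $\ell_j(t)$ of Section~\ref{sec:conf} depend only on the label.

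Job $j$ is {\em significant} for a label of group $g$ if $\ell_j(t_{g,h})>\eta h/\kappa_K^2$ for some height $h$. We guess the jobs that are significant for the label of their target machine, together with these labels. A guessed job is {\em allowed} only for its guessed label. Any other job is allowed for the labels for which it is not significant.

\begin{lemma}\label{guesses}
For fixed $\eps$ and $d$, the number of guesses is polynomial in the input length.
\end{lemma}
\begin{proof}
There are at most $\eps^{-11}+1$ groups. Fix one. By \eqref{tails}, its thresholds $t_{g,h}$ with $h\ge2$ lie in $[t_{\min},3]$. They form a monotone sequence whose length and number of possible values are both $O(\log(m/\eta)/\eta)$. There are $(m/\eta)^{O(1/\eta)}$ such sequences. There are only $O(\eta^{-2})$ smaller heights. For each of them the threshold has polynomially many possible values, as it is at most $1+\eta$ times the largest possible load, or equals $t_{\min}$.

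In the target, $\ell_j(t)\le1$ for every job. So only the constant number of heights below $\kappa_K^2/\eta$ can make a job significant. The values $\ell_j(t_{g,h})$ of the jobs of group $g$ add up to at most $h$, so each such height contributes at most $\kappa_K^2/\eta$ jobs. Thus a constant number of jobs is guessed.
\end{proof}

\subsection{The mixed integer program and its rounding}

\paragraph{Classes.}
A {\em level $k$ class} $\pi$ starts with a label of depth $q\ge k$ and with configurations $c_k,\ldots,c_q$. Here $c_r$ is a configuration for the type, speed and $\mu$ of the label, with $\Lambda=\Lambda_r$. For the light group we require $p_{c_r}\le2\eps^6$ for every $r$.

Intersecting one cell from each of these configurations gives a {\em part}. A part is {\em forbidden} if one of the cells is forbidden. It is {\em big} if it is not forbidden and one of the cells is big. The class also assigns an integer $n_Q\ge0$ to each big part $Q$. For every big cell of every $c_r$, the integers of its big parts must add up to its capacity.

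The integers $n_Q$ add up to at most $\Lambda_k^{27}$, and there are at most $2^{\Lambda_k^2}$ parts. The number of level $k$ classes is therefore at most
\[ 2^{3\Lambda_k}\cdot2^{\Lambda_k^{32}}\cdot2^{\Lambda_k^{30}}\le\kappa_k . \]
The configurations of a class have at most $\Lambda_k^7$ weights in total.

If $q>k$, the class {\em restricts} to a level $k+1$ class. This class is obtained by dropping $c_k$ and adding up the integers of the parts that merge into a common big part. We also use the term for repeated restriction.

Let $x\ge0$ be a number of machines, and let $z\ge0$ be a vector indexed by jobs. The pair $(x,z)$ {\em fits $\pi$ with slack $\Delta$} if
\begin{itemize}
\item $z$ vanishes on the forbidden parts;
\item $z(Q)\le n_Qx$ for every big part $Q$;
\item $w(z)\le(b+\Delta)x$ for every weight $w$ of $c_k,\ldots,c_q$, where $b$ is its bound.
\end{itemize}
If $x>0$, then $z/x$ fits each $c_r$ with slack $\Delta$. If $x=0$, then $z=0$, because all remaining jobs have positive means. The {\em cost} of the pair at $t$ is
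\[ \sum_jz_j\ell_j(t)+x\,e_\pi(t),\qquad\text{where }e_\pi(t)=\max_{k\le r\le q}\bigl(e_{c_r}(t)-1/M_r\bigr)^+ . \]
The cost is linear and non-negative. Restriction preserves fitting and does not increase the cost.

\paragraph{The program.}
Each pair $(g,h)$ has a {\em budget} $B_{g,h}$, initially $(1+4\eta)h$. The budget is {\em active at level $k$} if $h\le M_k$. All budgets are active at level $1$, and at most $2^{2\Lambda_k}$ are active at level $k$. Let $\Delta_k=\sum_{r<k}3/\kappa_r\le1$.

A {\em level $k$ solution} for a job set $J_k$ gives a pair $(x_\pi,z_\pi)$ to each level $k$ class, subject to the following constraints.
\begin{enumerate}
\item[(a)] The pair fits $\pi$ with slack $\Delta_k$. Moreover, $z_{\pi j}=0$ unless $j\in J_k$ and $j$ is allowed for the label of $\pi$.
\item[(b)] $\sum_\pi z_{\pi j}=1$ for every $j\in J_k$.
\item[(c)] For each active budget, the costs at $t_{g,h}$ of the classes of group $g$ add up to at most $B_{g,h}$.
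\item[(d)] For each level $K$ class, the sum of $x_\pi$ over the classes that equal it or restrict to it is an integer.
\item[(e)] $\sum_\pi x_\pi\le\sqrt{M_k}$.
\end{enumerate}
Our program asks for a level $1$ solution for all remaining jobs. It also requires that, for each group, type and speed, the sum of the corresponding $x_\pi$ is at most the number of such machines. The program has polynomial size and needs at most $\kappa_K$ integer variables. A mixed integer linear program with a fixed number of integer variables can be solved in polynomial time \cite{Len}.

\begin{lemma}\label{feasible}
For the correct guess, the program is feasible.
\end{lemma}
\begin{proof}
Take a non-empty target machine with job set $S$. Use its label, the configuration $c(S)$ at each level up to its depth, and $n_Q=|S\cap Q|$. If the machine is light, Lemma~\ref{complete} gives $p_{c_r}\le(1+\eta)\eps^6+1/M_r\le2\eps^6$. So this is a class, and $(1,S)$ fits it with slack $0$. By the same lemma and $\ell_S\le R_S$, its cost at $t$ is at most $(1+4\eta)R_S(t)$. Adding these pairs over all machines satisfies every constraint.
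\end{proof}

\paragraph{Making almost all jobs whole.}
Given a level $k$ solution, we keep $x$ fixed and replace $z$ by a vertex of the polytope defined by (a), (b) and (c). Variables that are forced to zero are omitted, including those of parts with $n_Q=0$. Apart from (b) and non-negativity, there are at most
\[ \kappa_k(\Lambda_k^{27}+\Lambda_k^7)+2^{2\Lambda_k}\le\kappa_k^2 \]
constraints. So at most $\kappa_k^2$ jobs are {\em split} among several classes. Every other job is {\em whole}, that is, it has $z_{\pi j}=1$ for one class.

The next lemma extracts an integral share from a large class and leaves all split jobs behind.

\begin{lemma}\label{peel}
Write $\kappa=\kappa_k$. Let $(x,z)$ be the pair of a class $\pi$ after this step, and suppose that $x\ge2\kappa^3+1$. Let $x''=\lfloor x-\kappa^3\rfloor$ and $x'=x-x''$. In polynomial time we can find a set $I$ of whole jobs of $\pi$ such that both $(x'',I)$ and $(x',z-I)$ fit $\pi$ with slack $\Delta_k+3/\kappa$.
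\end{lemma}
\begin{proof}
Let $\alpha=x''/x$, and let $y$ give the value $\alpha$ to each whole job of $\pi$. Consider the vectors with entries in $[0,1]$ on these jobs that agree with $y$ on every weight and on the sum over every big part. A vertex of this polytope has at most $\Lambda_k^{27}+\Lambda_k^7\le\kappa^2$ fractional entries. Start with the set $I$ of its entries equal to $1$.

For each big part $Q$, we have $|I\cap Q|\le\alpha z(Q)$. Add whole jobs of $\pi$ from $Q$ to $I$ until $|I\cap Q|=\lceil\alpha z(Q)\rceil$, or until none is left. The shortfall that we fill is due to the ceilings, the split jobs and the fractional entries. Hence at most $3\kappa^2$ jobs are added in total. It follows that $|w(I)-\alpha w(z)|\le3\kappa^2$ for every weight. Since $x',x''\ge\kappa^3$, both pairs satisfy the weight inequalities.

For a big part, $|I\cap Q|\le\lceil\alpha n_Qx\rceil=n_Qx''$. If $|I\cap Q|=\lceil\alpha z(Q)\rceil$, then $(z-I)(Q)\le(1-\alpha)z(Q)\le n_Qx'$. Otherwise $n_Q\ge1$ and only split jobs remain in $Q$, so $(z-I)(Q)\le\kappa^2\le n_Qx'$.
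\end{proof}

\paragraph{Passing to the next level.}
Let $k<K$. After making almost all jobs whole, we perform three steps.

First, we apply Lemma~\ref{peel} to every class with $x_\pi\ge2\kappa_k^3+1$. We take $x''$ unused machines of its group, type and speed, and give each the vector $I/x''$. Lemma~\ref{round} distributes $I$ among them so that every machine fits $c_k$ with slack $3D$. By Lemma~\ref{sound}, their job sets $S$ satisfy
\begin{equation}\label{pay}
\sum_SR_S((1+\eta)t)\le\ell_I(t)+x''e_\pi(t)+x''/M_k\qquad\text{for all }t\in\T .
\end{equation}
We subtract the cost of $(x'',I)$ at $t_{g,h}$ from each active budget $B_{g,h}$ of the group, and the class keeps $(x',z-I)$. After this step, $\sum_\pi x_\pi\le3\kappa_k^4\le\sqrt{M_{k+1}}$.

Second, we delete the classes whose label has depth $k$. Each job with a positive entry in such a class is set aside for the type of that class, and is removed from all classes. These labels have $s\mu<1/M_{k+1}$. By Lemma~\ref{sound}, the expected size of the whole jobs of such a class is at most $2x_\pi/M_{k+1}$. The same lemma, applied to a single job, bounds the expected size of each such split job by $2/M_{k+1}$. The total cost is at most $8\kappa_k^4/M_{k+1}\le1/\kappa_k$.

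Third, each level $k+1$ class receives the sum of the pairs of the classes that restrict to it.

The result is a level $k+1$ solution for the unassigned jobs. Constraint (a) holds by Lemma~\ref{peel}, and because removing jobs preserves fitting. Constraint (c) holds because costs are linear and do not grow under deletion or restriction. Constraint (d) holds because we subtracted only integers, and no deleted class restricts to a level $K$ class. Constraints (b) and (e) are immediate.

The numbers stay of polynomial length over all levels. Indeed, the polytope at each level depends only on the original values $x_\pi$ and on the integral decisions made so far, and not on the previous vertex.

\paragraph{The last level.}
At level $K$, all $x_\pi$ are integers. We make almost all jobs whole. For each class with $x_\pi>0$, we take $x_\pi$ unused machines of its group, type and speed, and give each the vector $z_\pi/x_\pi$. We then apply Lemma~\ref{round} to all these machines together.

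Whole jobs stay in their classes, and guessed jobs keep their labels. Each of the other at most $\kappa_K^2$ jobs goes to a label for which it is not significant. So every active budget is exceeded by at most $\eta h$, and the analogue of \eqref{pay} holds for each class.

Machines were taken only against equal amounts of $x$, so the program guarantees that enough of them are available. All jobs are now assigned. Those set aside have total expected size at most $2\eta$.

\paragraph{The cost of the assignment.}
Let $L$ be the resulting load vector, without the jobs that were set aside.

\begin{lemma}\label{final}
For the correct guess, $\E f(L)\le(1+O(\eps))\E f(L^*)+O(\eps)$ for every normalized $f$.
\end{lemma}
\begin{proof}
Write $R_g(t)=\sum_{i\in g}\E(L_i-t)^+$, and define $R^*_g(t)$ similarly for $L^*$. Fix $(g,h)$, and let $k$ be the last level at which its budget is active. By \eqref{pay}, (c), (e) and \eqref{params}, the machines scheduled at levels up to $k$ contribute at most $(1+5\eta)h+\eta$ to $R_g((1+\eta)t_{g,h})$. If $k<K$, then at most $\sqrt{M_{k+1}}$ machines are scheduled later. Each has mean load at most $3$, so together they contribute at most $\eta M_{k+1}\le\eta h$. Thus
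\[ R_g((1+\eta)t_{g,h})\le(1+6\eta)h+\eta . \]

Given $t\ge0$, let $t'$ be the least point of $\T$ that is at least $\max\{t,t_{\min}\}$. Let $h$ be the least height that is at least $R_g^*(t')$, which exists because $R_g^*\le m$. Then $t_{g,h}\le t'$ and $h\le(1+\eta)(R^*_g(t)+\eta)$. Also $t'\le(1+\eta)t+\eta/m$, and $R_g$ is non-increasing and $m$-Lipschitz. Consequently,
\[ R_g((1+\eta)^2t)\le(1+O(\eta))R_g^*(t)+O(\eta). \]
For a suitable $\lambda=1+O(\eta)$ with $\lambda\ge(1+\eta)^2$, the vector $V=L/\lambda$ therefore satisfies the first condition of Lemma~\ref{compare}.

Each non-empty light machine fits a configuration with $p_c\le2\eps^6$. By Lemma~\ref{sound}, its load exceeds $(1+\eta)\theta_0$ with at most this probability. This is the second condition, and Lemma~\ref{compare} proves the claim.
\end{proof}

We now restore the jobs that were set aside and the original sizes and speeds. The cost grows by a term of $O(\eta)$ and a factor of $(1+\eta)^2$. No step of the construction used $f$. After scaling $\eps$, Lemmas~\ref{guesses}, \ref{feasible} and \ref{final} give the following.

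\begin{corollary}\label{list}
For fixed $d$ and $\eps>0$, a deterministic polynomial time algorithm computes a list of assignments with the following property. For every assignment $\sigma^*$, the list contains an assignment $\sigma$ such that $\E f(L^\sigma)\le(1+\eps)\E f(L^{\sigma^*})$ for all monotone symmetric norms $f$.
\end{corollary}

To solve \prob, we estimate the cost of every member of the list by Lemma~\ref{eval}, and return the one with the smallest estimate. Given several norms $f_r$ with bounds $B_r>0$, we instead return the member that minimizes the largest estimated ratio $\E f_r(L^\sigma)/B_r$. If some assignment meets all the bounds, this member meets them within a factor of $1+O(\eps)$. This proves our main result.

\begin{theorem}
Problem \prob\ has a deterministic PTAS on uniformly related machines and, more generally, on machines of any fixed number of types with arbitrary speeds.
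\end{theorem}

\end{document}
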